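\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}

\title{Uniqueness of complete extremal K\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on the complement of any simple normal crossing divisor in a
compact K\"ahler manifold, two extremal metrics of Poincar\'e type in the same
K\"ahler class differ by an automorphism preserving the divisor. We also prove
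that a scalar-flat K\"ahler ALE metric is determined by its K\"ahler class and
its flat model at infinity. Both results come from the distance decreasing
property of the Calabi flow, applied to compactly supported perturbations.
\end{abstract}

\section{Introduction}
Let $(X,J,\omega)$ be a connected K\"ahler manifold of complex dimension $n$.
We write $d^c=\sqrt{-1}(\bar\partial-\partial)$ and
\[
\omega_\varphi=\omega+dd^c\varphi ,
\]
and we denote the Riemannian scalar curvature by $S$. Following Calabi
\cite{Ca}, the metric is called extremal if $\nabla S$ is real holomorphic.
On a compact manifold, an extremal metric is unique in its class up to
automorphisms. After the work of Bando-Mabuchi \cite{BM}, Chen \cite{Ch},
Donaldson \cite{Do} and Chen-Tian \cite{CT}, this was established in full by
Berman-Berndtsson \cite{BB}; see also Chen-P\u{a}un-Zeng \cite{CPZ}.

The main tool there is the geometry of the Mabuchi metric
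$\|\psi\|_\varphi^2=\int\psi^2\omega_\varphi^n$. Regard a path of functions
$\Phi_t$, $0\le t\le1$, as a function on $X\times\{t+\sqrt{-1}s\}$ which is
independent of $s$. It is a \emph{subgeodesic} if it is continuous and
$\omega+dd^c\Phi\ge0$. For a smooth path of K\"ahler potentials this means
$\ddot\Phi\ge|\nabla\dot\Phi|^2_{\omega_\Phi}$. We will use the following
result. Its first part is due to Chen \cite{Ch}, with the full $C^{1,1}$ bound
by Chu-Tosatti-Weinkove \cite{CTW}. Its second part is the sum of the slope
inequalities for the K-energy at the two ends of a geodesic
\cite[Theorem 1.1 and Lemma 3.5]{BB}.

\begin{thm}\label{compact}
Let $(Y,\theta)$ be a compact K\"ahler manifold and let $\psi_0,\psi_1$ be
smooth K\"ahler potentials. The supremum $\Phi$ of all subgeodesics lying below
$\psi_i$ at $t=i$ is a subgeodesic of class $C^{1,1}$ on $Y\times[0,1]$, with
$\Phi_i=\psi_i$ and $(\theta+dd^c\Phi)^{n+1}=0$. Its velocities
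$v_i=\dot\Phi_i$ satisfy
\begin{equation}\label{mono}
\int_Y v_0\,(S(\theta_{\psi_0})-\underline S)\,\theta_{\psi_0}^n\ \ge\
\int_Y v_1\,(S(\theta_{\psi_1})-\underline S)\,\theta_{\psi_1}^n ,
\end{equation}
where $\underline S$ is the average scalar curvature.
\end{thm}

Inequality \eqref{mono} is the infinitesimal form of the theorem of Calabi-Chen
\cite{CC} that the Calabi flow $\dot\psi=S-\underline S$ does not increase the
Mabuchi distance. Chen-Sun \cite{CS} used this property to prove uniqueness of
constant scalar curvature degenerations. Huang-Zheng \cite{HZ} used it to prove
that an extremal metric is stable under the flow. They regard the extremal
metric as an explicit solution, compare other solutions with it, and turn the
resulting weak information into smooth information by compactness and
regularity. No operator has to be inverted in this comparison.

In this note we apply a similar comparison, based on \eqref{mono}, to the uniqueness problem for
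complete noncompact metrics, in the two standard settings.

First we consider cusps. Let $(M,\theta)$ be a compact connected K\"ahler
manifold, let $D=\sum D_j$ be a simple normal crossing divisor with defining
sections $s_j$, $|s_j|\le1$, and let $X=M\setminus D$. For large $\lambda$ put
\[
\fu=\sum_j\log(\lambda-\log|s_j|^2),\qquad \omega_P=\theta-dd^c\fu .
\]
Call a smooth function on $X$ \emph{tame} if all its covariant derivatives of
positive order are bounded with respect to $\omega_P$. Following Auvray
\cite{Au}, a K\"ahler metric on $X$ is of \emph{Poincar\'e type in the class}
$[\theta]$ if it is uniformly equivalent to $\omega_P$ and has the form
$\theta+dd^c\phi$ with $\phi$ tame. Auvray constructed geodesics between such
metrics and proved uniqueness of constant scalar curvature metrics when $K_M+D$
is ample. Xu-Zheng \cite{XZ} proved uniqueness of constant scalar curvature
metrics when $D$ is smooth and has no holomorphic vector fields, and obtained
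conditional results for other smooth divisors. Xu \cite{Xu} treated extremal
metrics under the same assumption on $D$. We remove all of these assumptions.

\begin{thm}\label{poincare}
Let $D$ be any simple normal crossing divisor in $M$. If $\omega_0$ and
$\omega_1$ are extremal metrics of Poincar\'e type in the same class, then
$\omega_1=\sigma^*\omega_0$ for some $\sigma$ in the identity component of the
group of automorphisms of $M$ preserving $D$.
\end{thm}

Next we consider ALE metrics. Let $n\ge2$, and suppose that the complement of a
compact subset of $X$ is identified by a diffeomorphism with the complement of
a ball in $\R^{2n}/\Gamma$, where $\Gamma\subset U(n)$ is finite and acts freely
on the unit sphere. A K\"ahler metric $g$ is \emph{ALE} in this chart if, for
some $\tau>n-1$,
\[
|\partial^j(g-g_E)|=O(r^{-\tau-j})\qquad\text{for all }j\ge0 .
\]
Here $g_E$ is the flat metric, and the chart need not be holomorphic.
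Scalar-flat examples were found by LeBrun \cite{Le} and Calderbank-Singer
\cite{CaS}, among others, and they are the local models in the gluing theorem of
Arezzo-Pacard \cite{AP}. Uniqueness is classical in the Ricci-flat case
\cite{Jo}. Han-Viaclovsky \cite{HV} described the local moduli space in
dimension two. Yao \cite{Ya} constructed geodesics and proved uniqueness when
the class contains an ALE metric of non-positive Ricci curvature. He also showed
that this condition fails on $\mathcal O(-k)\to\mathbb P^{n-1}$ for every
$k\ne n$. To our knowledge the general case has remained open.

\begin{thm}\label{ale}
Let $\omega_0$ and $\omega_1$ be scalar-flat K\"ahler metrics on a complex
manifold $X$ which are ALE in the same chart. If $[\omega_0]=[\omega_1]$ in
$H^2(X,\R)$, then $\omega_0=\omega_1$.
\end{thm}

The proof in \cite{BB} perturbs the extremal equation and solves it by the
implicit function theorem. Along a cusp this requires a delicate Fredholm
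theory, and our argument avoids it. We take $\omega_1$ as the explicit solution
of the flow and compare it with the metrics $\omega_0+\epsilon\,dd^cf$, where
$f$ has compact support. Since $\epsilon$ may have either sign, \eqref{mono}
shows that the velocity pointing from $\omega_0$ to $\omega_1$ is a weak
solution of the Lichnerowicz equation. This way of using a monotonicity
inequality goes back to Minty \cite{Mi}. Elliptic regularity then produces a
holomorphic vector field. We never solve the flow itself, which can become
singular even on compact manifolds \cite{OA}.

\section{Localized distance decrease}
We first fix some notation. Let $\mathcal Df$ be the $J$-anti-invariant part of
the Hessian of a real function $f$. Then $\mathcal Df=0$ exactly when
$J\nabla f$ is a holomorphic Killing field, and in this case $f$ is called a
Killing potential. The Lichnerowicz operator
\[
Lf=2\mathcal D^*\mathcal Df
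=\Delta^2f+2\langle\Ric,dd^cf\rangle+\langle\nabla S,\nabla f\rangle
\]
is elliptic and formally self-adjoint. The variation of $S$ in the direction
$f$ is $-Lf+\langle\nabla S,\nabla f\rangle$. If $h$ is a Killing potential and
$\psi$ is invariant under $J\nabla h$, then
\[
h[\psi]=h+\langle\nabla h,\nabla\psi\rangle
\]
is a Hamiltonian of the same vector field with respect to $\omega_\psi$.

In this section $(X,\omega)$ is complete and extremal, and $S=S(\omega)$. We fix
a compact torus $T$ of holomorphic isometries, possibly trivial, whose Lie
algebra contains $J\nabla S$. For $T$-invariant K\"ahler potentials we set
\[
R(\psi)=S(\omega_\psi)-S[\psi].
\]
Thus $\dot\psi=R(\psi)$ is the modified Calabi flow of \cite{HZ}. We have
$R(0)=0$, and the linearization of $R$ at $0$ is $-L$. We also use the energy
\[
E(\psi)=\frac1{n+1}\sum_{j=0}^n\int_X\psi\,\omega^j\wedge\omega_\psi^{n-j},
\qquad dE_\psi(f)=\int_Xf\,\omega_\psi^n .
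\]
We make two assumptions, to be checked in the later sections.
\begin{itemize}
\item[(A)] Every compact subset of $X$ has a neighborhood which is
holomorphically isometric to an open subset of a compact K\"ahler manifold.
\item[(B)] For every compact $K\subset X$ and every $\delta>0$ there is
$\zeta\in C_c^\infty(X,[0,1])$ with $\zeta=1$ on $K$ and
$|\nabla\zeta|+|\nabla^2\zeta|\le\delta$.
\end{itemize}

We begin by showing that a geodesic between compactly supported potentials does
not see the rest of the compact manifold in (A).

\begin{lem}\label{local}
Let $0<c<1$ and let $\psi_0,\psi_1\in C_c^\infty(X)$ be $T$-invariant, with
$\omega_{\psi_i}\ge c\,\omega$. Put $\psi=\psi_1-\psi_0$. Suppose that
$W\in C^\infty_c(X)$ is non-negative, $\supp\psi_i\subset\supp W$, and
\begin{equation}\label{barrier}
dd^cW\le2c\,\omega,\qquad(|\nabla\psi|+|\nabla W|)^2\le c\,W .
\end{equation}
Embed a neighborhood of $T\cdot\supp W$ in $(Y,\theta)$ as in {\rm(A)}, and let
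$\Phi$ be the geodesic on $Y$ from $\psi_0$ to $\psi_1$. Then $\Phi$ vanishes
outside $\supp W$, and as a path on $X$ it is $T$-invariant. Its velocities
satisfy
\begin{gather}
\psi-W\le v_0\le\psi\le v_1\le\psi+W,\label{vel}\\
\int_Xv_0\,R(\psi_0)\,\omega_{\psi_0}^n\ge\int_Xv_1\,R(\psi_1)\,\omega_{\psi_1}^n,
\label{modmono}\\
\int_Xv_0\,\omega_{\psi_0}^n=E(\psi_1)-E(\psi_0).\label{energy}
\end{gather}
\end{lem}

\begin{proof}
Let $\ell_t=(1-t)\psi_0+t\psi_1$ and $\underline\Phi_t=\ell_t-t(1-t)W$. By
\eqref{barrier} we have $\omega_{\underline\Phi_t}\ge\frac c2\omega$ and
\[
|\nabla\partial_t\underline\Phi|^2_{\omega_{\underline\Phi}}
\le\frac2c(|\nabla\psi|+|\nabla W|)^2\le2W=\partial_t^2\underline\Phi .
\]
So $\underline\Phi$, extended by zero, is a subgeodesic on $Y$. Since $\Phi$ is
convex in $t$, we get $\underline\Phi\le\Phi\le\ell$. This gives the statement
on the support and \eqref{vel}. For $g\in T$, the path $\Phi\circ g$ extends by
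zero to a subgeodesic on $Y$ with the same end points. Hence
$\Phi\circ g\le\Phi$ for all $g\in T$, and $\Phi$ is invariant.

Let $h=1$ or $h=S$, and let $\Psi_t$ be any smooth $T$-invariant path with
compact support. No positivity is needed for the following computation. From
$\iota_{J\nabla h}\omega_\Psi=-d(h[\Psi])$ we get
\[
n\,d(h[\Psi])\wedge d^c\dot\Psi\wedge\omega_\Psi^{n-1}
=\langle\nabla h,\nabla\dot\Psi\rangle\,\omega_\Psi^n ,
\]
and an integration by parts gives
\begin{equation}\label{cons}
\frac d{dt}\int_X\dot\Psi\,h[\Psi]\,\omega_\Psi^n
=\int_Xh[\Psi]\left(\ddot\Psi\,\omega_\Psi^n
-n\,d\dot\Psi\wedge d^c\dot\Psi\wedge\omega_\Psi^{n-1}\right).
\end{equation}
Extend $\Phi-\ell$ across $t=0,1$ by odd reflection, mollify it, and average over
$T$. This gives paths $\Psi$ from $\psi_0$ to $\psi_1$, supported in a fixed
compact set, which converge to $\Phi$ in $C^1$ and in every $W^{2,p}$,
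$p<\infty$. The bracket in \eqref{cons} vanishes almost everywhere for $\Phi$,
so for $\Psi$ it tends to zero in $L^1(X\times[0,1])$. Integrating \eqref{cons}
in $t$, we obtain
\[
\int_Xv_0\,h[\psi_0]\,\omega_{\psi_0}^n=\int_Xv_1\,h[\psi_1]\,\omega_{\psi_1}^n .
\]
The velocities are supported where $\theta=\omega$. Combining these two
identities with \eqref{mono} therefore gives \eqref{modmono}. Finally
$E(\psi_1)-E(\psi_0)=\int_0^1\int_X\dot\Psi\,\omega_\Psi^n\,dt$, and
\eqref{cons} with $h=1$ gives \eqref{energy} in the limit.
\end{proof}

We now compare small perturbations of $\omega$ with a second stationary point
of the modified flow.

\begin{prop}\label{main}
Let $\varphi$ be a smooth $T$-invariant K\"ahler potential with $R(\varphi)=0$.
Let $\varphi_k\in C_c^\infty(X)$ be $T$-invariant, and equal to $\varphi$ on any
given compact set for large $k$. Suppose that there are $0<c<1$ and a bounded
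smooth function $w>0$ such that
\begin{gather}
\omega_{\varphi_k}\ge c\,\omega,\qquad dd^cw\le c\,\omega,\qquad
|\nabla w|^2\le\frac c{16}w,\qquad|\nabla\varphi_k|^2\le\frac c{16}w,\label{h1}\\
\delta_k:=\int_X(|\varphi_k|+w)\,|R(\varphi_k)|\,\omega_{\varphi_k}^n
\longrightarrow0.\label{h2}
\end{gather}
Then there are geodesics $\Phi^k$ from $0$ to $\varphi_k$ as in
Lemma~\ref{local}, with initial velocities $u_k$, and a smooth $T$-invariant
function $u$ such that, along a subsequence, $u_k-\varphi_k\to u-\varphi$ in the
weak$^*$ topology of $L^\infty(X)$. Moreover
\[
Lu=0,\qquad\varphi-w\le u\le\varphi .
\]
\end{prop}

\begin{proof}
Fix a base point. By (B), choose $\zeta_k$ equal to $1$ on $\supp\varphi_k$ and
on the ball of radius $k$. Since $w$ and $\nabla w$ are bounded, we can take the
derivatives of $\zeta_k$ so small that $W_k=\zeta_k^2w$ satisfies
\[
dd^cW_k\le2c\,\omega,\qquad|\nabla W_k|\le\tfrac12\sqrt{c\,W_k}.
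\]
For each $k$ fix one compact manifold $Y_k$ as in Lemma~\ref{local}. The lemma
applies to the pair $(0,\varphi_k)$ and gives $-w\le u_k-\varphi_k\le0$. Passing
to a subsequence, we get a $T$-invariant limit $u$ with
$\varphi-w\le u\le\varphi$.

Let $f\in C_c^\infty(X)$ be $T$-invariant. Choose $\epsilon_0>0$ so that
\[
\omega_{\epsilon f}\ge c\,\omega,\qquad
|\epsilon\nabla f|\le\tfrac14\sqrt{c\,w}\qquad\text{for }|\epsilon|\le\epsilon_0 .
\]
For large $k$ we have $\zeta_k=1$ and $\varphi_k=\varphi$ near $\supp f$. Then
Lemma~\ref{local} applies to the pair $(\epsilon f,\varphi_k)$, with the same
$W_k$ and $Y_k$. Denote the velocities by $v_0^\epsilon$ and $v_1^\epsilon$.

A convex combination of subgeodesics is a subgeodesic. So the geodesic is a
concave function of $\epsilon$ at each point of $Y_k\times[0,1]$. It is linear
in $\epsilon$ at $t=0$, and therefore $v_0^\epsilon$ is concave in $\epsilon$.
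By \eqref{vel}, the concave function
$\epsilon\mapsto v_0^\epsilon+\epsilon f-\varphi_k$ takes values in $[-w,0]$ on
$[-\epsilon_0,\epsilon_0]$. It follows that
\begin{equation}\label{lip}
|v_0^\epsilon-u_k|\le|\epsilon|\left(|f|+w/\epsilon_0\right).
\end{equation}

The function $R(\varphi_k)$ vanishes on $\supp f$, and
$|v_1^\epsilon|\le|\varphi_k|+w$ elsewhere. Thus \eqref{modmono} gives
\[
\int_Xv_0^\epsilon\,R(\epsilon f)\,\omega_{\epsilon f}^n\ge-\delta_k .
\]
The form $R(\epsilon f)\,\omega_{\epsilon f}^n$ is supported in $\supp f$ and
equals $(-\epsilon Lf+O(\epsilon^2))\,\omega^n$. By \eqref{lip},
\[
\epsilon\int_Xu_k\,Lf\,\omega^n\le C\epsilon^2+\delta_k ,
\]
where $C$ does not depend on $k$ or $\epsilon$. Let $k\to\infty$, and then let
$\epsilon\to0$ from both sides. We obtain $\int_Xu\,Lf\,\omega^n=0$. Since $u$
and $L$ are $T$-invariant, averaging shows that this holds for every
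$f\in C_c^\infty(X)$. By elliptic regularity, $u$ is smooth and $Lu=0$.
\end{proof}

\section{Metrics of Poincar\'e type}
Let $X=M\setminus D$. We recall some elementary properties of a metric $\omega$
of Poincar\'e type; see \cite[Section 1]{Au}. It is complete, it has finite
volume, and $\omega\ge c\,\theta$ for some $c>0$. It has uniformly bounded
geometry in quasi-coordinates, so $S$ is tame and the interior Schauder
estimates hold uniformly. Tameness may be measured by $\omega$ instead of
$\omega_P$. The function $\fu\ge1$ is tame, is comparable to one plus the
distance from a base point, and lies in every $L^p$, $p<\infty$. In particular
tame functions are $O(\fu)$. By Gaffney's form of Stokes' theorem \cite{Ga}, we
may therefore integrate by parts in products of tame functions and their
derivatives. For example, a tame solution of $Lf=0$ is a Killing potential.

\begin{lem}\label{AP}
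A metric of Poincar\'e type satisfies {\rm(A)} and {\rm(B)}.
\end{lem}

\begin{proof}
For (B) we use cutoff functions of $\fu/k$. For (A), write
$\omega=\theta+dd^c\phi$ and let $K\subset X$ be compact. Choose a smooth
function $\chi$ on $M$ which is $0$ near $K$ and $1$ near $D$, and put
\[
\phi'=\phi+\delta\chi\sum_j\log|s_j|^2 .
\]
On $X$ the form $dd^c(\chi\sum\log|s_j|^2)$ is bounded by a multiple of
$\theta$. So $\theta+dd^c\phi'>0$ on $X$ for small $\delta>0$. Since
$\phi=O(\fu)$, the function $\phi'$ tends to $-\infty$ along $D$. The regularized
maximum of $\phi'$ and a very negative constant is a smooth K\"ahler potential
on $M$ which equals $\phi$ near $K$.
\end{proof}

To apply Proposition~\ref{main} we must arrange that the two metrics have the
same extremal vector field. We adapt the arguments of Calabi \cite{Ca} and
Futaki-Mabuchi \cite{FM} from the compact case.

Let $\fg$ be the space of real holomorphic vector fields on $X$ of the form
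$V=\nabla a+J\nabla b$, with $a,b$ tame. Equivalently,
$\iota_V\omega=d^ca-db$. For holomorphic $V$ we have
\[
\iota_Vdd^c\psi=d^c(V\psi)+d((JV)\psi),\qquad \mathcal L_V\omega=dd^ca .
\]
These formulas show that $\fg$ is the same for all metrics of Poincar\'e type in
the class, and that it is closed under brackets. It is also closed under $J$.
Each $V\in\fg$ is bounded, so it extends holomorphically to $M$ and its flow
$\sigma_t$ preserves $X$. Hence $\fg$ is a finite dimensional complex Lie
algebra, and it generates a connected group $G$ of automorphisms of $M$
preserving $D$. All derivatives of $V$ are bounded, and
\begin{equation}\label{flow}
\sigma_t^*\omega=\omega+dd^c\int_0^ta\circ\sigma_s\,ds .
\end{equation}
So $G$ preserves the set of metrics of Poincar\'e type in the class.

For a given metric, let $\fk\subset\fg$ be the subalgebra of fields $J\nabla b$,
where $b$ is a tame Killing potential. If the metric is extremal, we choose a
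maximal abelian subalgebra $\ft\subset\fk$ containing $J\nabla S$.

\begin{lem}\label{torus}
Let $\omega_0,\omega_1$ be as in Theorem~\ref{poincare}, with subalgebras
$\ft_0,\ft_1$. After pulling back $\omega_1$ by an element of $G$, we have
$\ft_0=\ft_1$ and $\omega_1=\omega_0+dd^c\varphi$, where $\varphi$ is tame and
$\ft_0$-invariant. Moreover $R(\varphi)=0$, where $R$ is defined with respect to
$\omega_0$.
\end{lem}

\begin{proof}
We claim that for any extremal metric, $\ft+J\ft$ is a Cartan subalgebra of
$\fg$. It is abelian, so we must show that it contains every
$V=\nabla a+J\nabla b$ which normalizes it. For $\xi\in\ft$ we have
$(\operatorname{ad}\xi)^2V=0$. Since $\operatorname{ad}\xi$ is skew-symmetric for
the $L^2$ product on vector fields, $[\xi,V]=0$. Then $\xi a+\sqrt{-1}\,\xi b$
is a bounded holomorphic function on $X$. It extends to $M$, so it is constant,
and its integral is zero. Thus $a$ and $b$ are $\ft$-invariant.

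The function $a+\sqrt{-1}b$ lies in the kernel of the complex Lichnerowicz
operator. This operator is a multiple of $L$ plus an imaginary multiple of the
derivative along $J\nabla S$ \cite{Ca}. Since $J\nabla S\in\ft$, we get
$La=Lb=0$. So $J\nabla a$ and $J\nabla b$ lie in $\fk$ and commute with $\ft$.
By maximality they lie in $\ft$, which proves the claim.

Cartan subalgebras of a complex Lie algebra are conjugate under inner
automorphisms. So we may assume that $\ft_0+J\ft_0=\ft_1+J\ft_1$. Let
$\xi\in\ft_0$, and write $\xi=\nabla a+J\nabla b$ with gradients taken with
respect to $\omega_1$ and with $J\nabla a,J\nabla b\in\ft_1$. The Poisson bracket
$(J\nabla b)a$ is constant and has integral zero. Hence
$\xi a=|\nabla a|^2_{\omega_1}$. But $\xi$ preserves $\omega_0^n$, so
$\int_X(\xi a)\,\omega_0^n=0$. Thus $a$ is constant and $\xi\in\ft_1$. By
symmetry $\ft_0=\ft_1$. For $\xi\in\ft_0$ the tame function $\xi\varphi$ is
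pluriharmonic and has integral zero, so it vanishes.

It remains to show that $R(\varphi)=0$. Let $P$ be the space of tame functions
$h$ whose Hamiltonian field for $\omega_0$ lies in $\ft_0$. It contains the
constants and $S_0=S(\omega_0)$. Put $\omega_t=\omega_0+t\,dd^c\varphi$,
$S_t=S(\omega_t)$ and $h_t=h[t\varphi]$. In the metric $\omega_t$ we have
$\dot h_t=\langle\nabla h_t,\nabla\varphi\rangle$ and $Lh_t=0$. Therefore, for
$h,h'\in P$,
\begin{align*}
\frac d{dt}\int_Xh_th'_t\,\omega_t^n
&=\int_X\operatorname{div}(h_th_t'\nabla\varphi)\,\omega_t^n=0,\\
\frac d{dt}\int_Xh_tS_t\,\omega_t^n
&=\int_X\big(\operatorname{div}(h_tS_t\nabla\varphi)-h_tL\varphi\big)\,\omega_t^n=0 .
\end{align*}
Taking $h'=S_0$, we see that $R(\varphi)=S_1-S_0[\varphi]$ is orthogonal to
every $h[\varphi]$ in $L^2(\omega_1^n)$. Since the extremal field of $\omega_1$
lies in $\ft_0$, the function $R(\varphi)$ is itself of the form $h[\varphi]$.
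Hence it is zero.
\end{proof}

We can now prove the first theorem.

\begin{proof}[Proof of Theorem~\ref{poincare}]
Normalize the metrics as in Lemma~\ref{torus}, and write $\omega=\omega_0$ and
$\ft=\ft_0$. The isometry group of a complete manifold of finite volume is
compact, because a fixed ball has only boundedly many disjoint translates. So
the closure $T$ of $\exp\ft$ in this group is a compact torus. It acts
holomorphically on $X$ and preserves $\varphi$.

Let $\rho\ge1$ be the average of $\fu$ over $T$. It is tame. It is comparable to
$\fu$, since $T$ changes the distance from a base point by a bounded amount. Fix
a smooth $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on
$[2,\infty)$, and put
\[
\chi_k=\chi\Big(\frac{\log\rho}{\log k}\Big),\qquad\varphi_k=\chi_k\varphi .
\]
For $j\ge1$ we have $|\nabla^j\chi_k|\le C_j/(\rho\log k)$, while
$|\varphi|\le C\rho$. So the derivatives of $\varphi_k$ of each positive order
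are bounded uniformly in $k$, and
\[
\omega_{\varphi_k}=(1-\chi_k)\,\omega+\chi_k\,\omega_\varphi+O(1/\log k).
\]
Thus \eqref{h1} holds for large $k$, with $w$ a large constant. The functions
$R(\varphi_k)$ are uniformly bounded and vanish on $\{\rho<k\}$. Hence
\[
\delta_k\le C\int_{\{\rho\ge k\}}\rho\,\omega^n\longrightarrow0 .
\]

Proposition~\ref{main} gives a $T$-invariant solution of $Lu=0$ with $u-\varphi$
bounded. The oscillation of $u$ on unit balls is bounded and $L$ annihilates
constants, so the Schauder estimates show that $u$ is tame. Hence $u$ is a
Killing potential. As $u$ is $T$-invariant, $J\nabla u\in\ft$ by maximality. Let
$\sigma_t\in G$ be the flow of $\nabla u$, and put
\[
y_t=\int_0^tu\circ\sigma_s\,ds .
\]
By \eqref{flow}, $\omega_{y_t}=\sigma_t^*\omega$. We will show that
$\varphi=y_1$.

Fix $p\in X$. The map
$\gamma(t+\sqrt{-1}s)=\exp(-t\nabla u-sJ\nabla u)\,p$ is holomorphic, and
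$\gamma^*\omega=|\nabla u|^2(\sigma_{-t}p)\,dt\wedge ds$. We restrict
$\omega+dd^c\Phi^k\ge0$ to the graph of $\gamma$. Since $\Phi^k$ is
$T$-invariant, we get
\[
\frac{d^2}{dt^2}\,\Phi^k_t(\sigma_{-t}p)\ge-|\nabla u|^2(\sigma_{-t}p)
=\frac{d^2}{dt^2}\,y_t(\sigma_{-t}p)
\]
in the sense of distributions. So $t\mapsto(\Phi^k_t-y_t)(\sigma_{-t}p)$ is
convex. It vanishes at $t=0$, where its derivative is $u_k(p)-u(p)$. Therefore
\[
(\varphi_k-y_1)\circ\sigma_{-1}\ge u_k-u .
\]
Passing to the weak limit, we find $\varphi\ge y_1$.

On the other hand, $E(\varphi_k)=\int_Xu_k\,\omega^n$ by \eqref{energy}. The
volume is finite and $|\varphi_k|\le C\rho$, so we may pass to the limit:
\[
E(\varphi)=\int_Xu\,\omega^n
=\int_0^1\!\!\int_X\dot y_t\,\omega_{y_t}^n\,dt=E(y_1).
\]
Hence
\[
0=E(\varphi)-E(y_1)=\frac1{n+1}\sum_{j=0}^n
\int_X(\varphi-y_1)\,\omega_\varphi^j\wedge\omega_{y_1}^{n-j}.
\]
The integrands are non-negative, so $\varphi=y_1$ and
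$\omega_1=\sigma_1^*\omega_0$.
\end{proof}

\section{ALE metrics}
In this section $T$ is trivial and $S=0$, so that $R(\psi)=S(\omega_\psi)$. We
extend $r$ to a smooth function $r\ge1$ on $X$. The notation $O(r^\beta)$ for a
tensor includes the bound $O(r^{-j+\beta})$ for its $j$-th derivatives.
Decreasing $\tau$, we assume that $n-1<\tau<n-\frac12$.

We need the structure theorem of Hein-R\u{a}sdeaconu-\c{S}uvaina \cite{HRS},
which builds on Hein-LeBrun \cite{HL}. It says that an ALE K\"ahler manifold $X$
is a resolution of an affine variety $Z$, where $Z=\C^n/\Gamma$ if $n\ge3$ and
$Z$ is a deformation of $\C^2/\Gamma$ if $n=2$. The singularities of $Z$ are
isolated, and they are rational by \cite{El}. In particular
$H^1(X,\mathcal O)=0$.

\begin{lem}\label{AA}
A scalar-flat K\"ahler ALE metric $\omega$ satisfies {\rm(A)} and {\rm(B)}.
\end{lem}

\begin{proof}
For (B) we use cutoff functions of $r/k$. For (A), choose an embedding
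$Z\subset\C^N$ whose projective closure $\overline Z$ is smooth at infinity.
This is possible: if we resolve a given closure by blowing up an ideal supported
at infinity, then a large multiple of the hyperplane minus the exceptional
divisor is ample and supported at infinity. Attaching $\overline Z\setminus Z$
to $X$ gives a compact Moishezon manifold $Y$.

There are no nonzero holomorphic $2$-forms on $Y$. For $n\ge3$ this holds
because $Y$ is dominated by $\mathbb P^n$. For $n=2$, such a form $s$ is square
integrable on $X$, and $|s|^2$ is subharmonic because $S=0$. By the mean value
inequality $|s|\to0$ at infinity, so $s=0$. By the Hodge decomposition of $Y$,
every class in $H^2(Y,\R)$ contains a closed real $(1,1)$-form.

Since $H^2(S^{2n-1}/\Gamma,\R)=0$, the class $[\omega]$ has a compactly
supported representative, and so it extends to $Y$. As $H^1(X,\mathcal O)=0$, we
can write $\omega=\theta+dd^c\phi$ on $X$, with $\theta$ a smooth closed
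$(1,1)$-form on $Y$.

Let $\rho=\log(1+|z|^2)$, pulled back from $\C^N$ to $X$. The form $dd^c\rho$
extends smoothly to $Y$ and is positive outside a compact subset of $X$. Choose
$a$ so large that $\{\rho<a\}$ contains this subset and the compact set given in
(A). For large $A$, the form $\theta+A\,dd^c\rho$ is positive on
$Y\setminus\{\rho<a\}$. Also the function $A(\rho-a-1)$ is less than $\phi-1$ on
$\{\rho=a\}$ and greater than $\phi+1$ on $\{\rho=a+2\}$. We glue it to $\phi$ by
a regularized maximum on $\{a\le\rho\le a+2\}$. The result is a K\"ahler form on
$Y$ which equals $\omega$ on $\{\rho<a\}$.
\end{proof}

Next we show that the potential between the two metrics decays. We use two
standard facts from the weighted theory of the Laplacian \cite{Ba}. Let
$\beta\notin\mathbb Z$. If $\beta>2-2n$, then every function $O(r^{\beta-2})$ on
$X$ is the Laplacian of a function $O(r^\beta)$. For any such non-integer
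weight, without the lower bound, the same holds for the flat Laplacian
$\Delta_E$ outside a ball in $\R^{2n}$.

\begin{lem}\label{decay}
In the situation of Theorem~\ref{ale}, we have
$\omega_1=\omega_0+dd^c\varphi$ with $\varphi=O(r^{-\gamma})$ for some
$\gamma>n-2$.
\end{lem}

\begin{proof}
Write $\omega=\omega_0$. Solve
$\Delta\varphi=\operatorname{tr}_\omega(\omega_1-\omega)$ with
$\varphi=O(r^{2-\tau})$. The form $\eta=\omega_1-\omega-dd^c\varphi$ is exact,
primitive and of type $(1,1)$, hence harmonic, and $\eta=O(r^{-\tau})$. On the
universal cover of the end its components satisfy
$\Delta_E\eta=O(r^{-2-2\tau})$. It follows that
\[
\eta=r^{2-2n}\eta_0+O(r^{-2\tau}),
\]
where $\eta_0$ has constant coefficients. The equation $d\eta=0$ gives
$dr\wedge\eta_0=0$ at every point, so $\eta_0=0$.

Radial integration from infinity now gives a primitive $O(r^{1-2\tau})$ of
$\eta$ on the end. Since $\eta$ is exact and $H^1(S^{2n-1}/\Gamma,\R)=0$, this
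primitive agrees near infinity with a global one. By Stokes' theorem
\[
\int_{\{r\le R\}}\eta\wedge\eta\wedge\omega^{n-2}=O(R^{2n-4\tau})\longrightarrow0 .
\]
The integrand is a negative multiple of $|\eta|^2\omega^n$. Hence $\eta=0$ and
$\omega_1=\omega_\varphi$.

The equation $S(\omega_\varphi)=S(\omega)$ gives
$\Delta_E^2\varphi=O(r^{-2-2\tau})$. So on the end $\varphi$ is the sum of a term
$O(r^{2-2\tau})$ and a biharmonic function which is $O(r^{2-\tau})$. If $n\ge3$,
the latter decays, and so it is $O(r^{4-2n})$. In this case we can take
$\gamma=2n-4$.

If $n=2$, expansion in spherical harmonics gives
$\varphi=a\log r+b+O(r^{2-2\tau})$. Then
$F=\log(\omega_\varphi^2/\omega^2)=2a\,r^{-2}+O(r^{-2\tau})$. Since both metrics
are scalar-flat,
\[
0=\Ric(\omega_\varphi)\wedge\omega_\varphi-\Ric(\omega)\wedge\omega
=d\left(d^c\varphi\wedge\Ric(\omega)-\tfrac12\,d^cF\wedge\omega_\varphi\right).
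\]
Integrate over $\{r\le R\}$ and let $R\to\infty$. The first boundary term is
$O(R^{-\tau})$, and the second tends to a nonzero multiple of $a$. Hence $a=0$.
After subtracting $b$ we can take $\gamma=2\tau-2>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ale}]
Let $\omega=\omega_0$, and let $\varphi$ and $\gamma$ be given by
Lemma~\ref{decay}. With $\chi$ as in the previous section, put
\[
\varphi_k=\chi(r/k)\,\varphi,\qquad w=A\,(1+r^2/\Lambda^2)^{-\gamma-1}.
\]
For large $k$ we have $\omega_{\varphi_k}\ge c\,\omega$ and
$|\nabla\varphi_k|^2\le Cr^{-2\gamma-2}$, with uniform constants. We first choose
$A$ so that $|\nabla\varphi_k|^2\le cw/16$ for every $\Lambda\ge1$. Since
\[
|\nabla w|^2\le CA\Lambda^{-2}w,\qquad|\nabla^2w|\le CA\Lambda^{-2},
\]
we can then choose $\Lambda$ so that \eqref{h1} holds. The function
$R(\varphi_k)$ is supported in $\{k\le r\le2k\}$, where it is bounded by
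$Ck^{-4-\gamma}$. Hence
\[
\delta_k\le Ck^{2n-4-2\gamma}\longrightarrow0 .
\]

Proposition~\ref{main} gives a solution of $Lu=0$ with $u\le\varphi$ and
$|u|\le Cr^{-\gamma}$. By the scaled Schauder estimates, $u=O(r^{-\gamma})$. We
integrate $uLu$ by parts over $\{r\le R\}$. The boundary terms are
$O(R^{2n-4-2\gamma})$, so $\mathcal Du=0$.

Thus $\xi=J\nabla u$ is a Killing field which decays together with its
derivatives. As a Killing field it satisfies
$|\nabla^2\xi|\le C|\mathrm{Rm}|\,|\xi|\le Cr^{-2-\tau}|\xi|$. Integrating twice
along rays from infinity, we get
\[
\sup_{r\ge R}|\xi|\le CR^{-\tau}\sup_{r\ge R}|\xi| .
\]
So $\xi$ vanishes near infinity, and hence everywhere. Therefore $u=0$, and
$\varphi\ge0$. Exchanging $\omega_0$ and $\omega_1$ gives $-\varphi\ge0$. Hence
$\omega_0=\omega_1$.
\end{proof}

\begin{cor}
Let $X$ be a resolution of $\C^n/\Gamma$, and let $K\subset U(n)$ be a connected
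group which normalizes $\Gamma$ and whose action lifts to $X$. Then every
scalar-flat K\"ahler metric on $X$ which is ALE in the standard chart is
$K$-invariant. In particular, such a metric is $U(n)$-invariant on
$\mathcal O(-k)\to\mathbb P^{n-1}$, and it is toric on the minimal resolution of
a cyclic quotient surface singularity.
\end{cor}

\begin{proof}
For $g\in K$, the metric $g^*\omega$ is scalar-flat, is ALE in the same chart,
and is cohomologous to $\omega$. By Theorem~\ref{ale} it equals $\omega$.
\end{proof}

\end{document}
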